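\documentclass[10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
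\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Cubic covers and the first eigenvalue of closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct towers of closed hyperbolic $3$-manifolds, in infinitely many commensurability classes and with injectivity radius tending to infinity, whose first positive Laplace eigenvalue is exactly $8/9$. The eigenfunctions are counterparts on compact quotients of Kubota's cubic theta function, whose construction by Eisenstein series requires cusps.

The manifolds are non-congruence triple covers of congruence manifolds, and the result follows from a cubic Shimura correspondence for cocompact lattices in $\SL_2(\C)$. In particular, when the quaternion algebra is ramified at every prime of the level, we show that the new spectrum of the cover consists of $54$ copies of the spectrum of a congruence manifold, transformed by $\lambda\mapsto(8+\lambda)/9$.
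\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F=\Q(\sqrt{-3})$, let $D$ be a quaternion division algebra over $F$, and let $G$ be the algebraic group of elements of reduced norm one in $D$. A congruence subgroup $\Gamma\subset G(F)$ is a cocompact lattice in $\SL_2(\C)$. If $\Gamma$ is small enough, cubic reciprocity gives a character
\[
\chi:\Gamma\longrightarrow\mu,
\]
where $\mu\subset F^\times$ is the group of cube roots of unity.

When $D$ is replaced by $M_2(F)$, this is Kubota's character. The corresponding Eisenstein series has a residue, the cubic theta function, which is a square-integrable Laplace eigenfunction with eigenvalue $8/9$. This number lies below the bottom $1$ of the spectrum of hyperbolic space $\HH^3$. On a compact quotient there are no Eisenstein series, and we know of no earlier example of a closed hyperbolic $3$-manifold with an exactly known eigenvalue in $(0,1)$. Nor do we know of an earlier infinite family of such manifolds whose first positive eigenvalue $\lambda_1$ has been determined.

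We prove that the eigenvalue $8/9$ occurs for every $D$, and that it is the first positive eigenvalue of $\ker(\chi)\backslash\HH^3$. This is deduced from a formula for the multiplicity of every irreducible representation in $L^2(\Gamma\backslash\SL_2(\C),\chi)$.

\subsection{Main results}

Put $\fl=(\sqrt{-3})$, let $\Ram(D)$ be the set of primes at which $D$ is ramified, and fix a maximal order $\cO\subset D$. Let $S$ be a finite set of primes containing $\Ram(D)\cup\{\fl\}$, and let
\[
\mathfrak{n}=\prod_{v\in S}\pp_v^{m_v}
\]
be an ideal whose exponents are sufficiently large (see Definition~\ref{def:level}). Denote by $\Gamma\subset\Gamma'$ the principal congruence subgroups of levels $\mathfrak n$ and $3^{-1}\mathfrak n$ in the group of norm one units of $\cO$. We consider the closed hyperbolic manifolds
\[
\widetilde M=\ker(\chi)\backslash\HH^3\longrightarrow M=\Gamma\backslash\HH^3\longrightarrow M'=\Gamma'\backslash\HH^3.
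\]
Our formulas are simplest under the hypothesis
\begin{equation}\label{eq:ram}
\fl\in\Ram(D)\quad\text{and}\quad S=\Ram(D).\tag{ram}
\end{equation}
For example, one can take $S=\Ram(D)=\{\fl,(2)\}$.

\subsubsection{The correspondence}

For $k\in\Z$ and $s\in\C$, let $\pi_{k,s}$ be the representation of $\SL_2(\C)$ obtained by normalized induction from the character
\[
\xi_{k,s}(\diag(z,z^{-1}))=(z/|z|)^k|z|^{2s}.
\]
On irreducible unitary representations, define
\[
\triv^\flat=\pi_{0,1/3},\qquad \pi_{3k,s}^\flat=\pi_{k,s/3},
\]
and leave $\pi_{k,s}^\flat$ undefined when $3\nmid k$. The map $\rho\mapsto\rho^\flat$ is injective, and its values are irreducible and unitary. Write $m(\tau;\Gamma,\chi)$ for the multiplicity of $\tau$ in $L^2(\Gamma\backslash\SL_2(\C),\chi)$, and omit $\chi$ from the notation for the trivial character.

\begin{ithm}[Corollary~\ref{cor:ram}]\label{thmA}
Assume \eqref{eq:ram}. Then $m(\tau;\Gamma,\chi)=0$ unless $\tau$ is of the form $\rho^\flat$, and
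\[
m(\rho^\flat;\Gamma,\chi)=27\,m(\rho;\Gamma').
\]
\end{ithm}

Theorem~\ref{thm:main} gives the corresponding formula for arbitrary $D$ and $S$.

\subsubsection{Applications to the first eigenvalue}

The constant functions on a congruence manifold therefore give rise to a complementary series representation twisted by $\chi$. The known bounds towards Selberg's conjecture show that no smaller positive eigenvalue occurs.

\begin{ithm}[Theorem~\ref{thm:first} and Corollary~\ref{cor:tower}]\label{thmB}
For every $D$ and $\mathfrak n$ as above, $\chi$ has order $3$ and
\[
\lambda_1(\widetilde M)=\frac89.
\]
Every other positive eigenvalue of $\widetilde M$ is at least $975/1024$.

Consequently, the commensurability class of every closed arithmetic hyperbolic $3$-manifold with invariant trace field $\Q(\sqrt{-3})$ contains a tower of closed manifolds, with injectivity radius tending to infinity, all of which have $\lambda_1=8/9$.
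\end{ithm}

\subsubsection{Applications to the full spectrum}

Write $\spec$ for the Laplace spectrum on functions, counted with multiplicity.

\begin{ithm}[Theorem~\ref{thm:spec}]\label{thmC}
Assume \eqref{eq:ram}. Then
\[
\spec(\widetilde M)=\spec(M)\ \sqcup\ 54\cdot\Bigl\{\frac{8+\lambda}{9}:\lambda\in\spec(M')\Bigr\}.
\]
In particular, $\lambda_1(\widetilde M)$ has multiplicity exactly $54$. Moreover,
\[
b_1(\widetilde M)=b_1(M)+54\dim H^1\bigl(\Gamma',\Sym^2\C^2\otimes\overline{\Sym^2\C^2}\bigr).
\]
\end{ithm}

If $S$ contains primes at which $D$ splits, the multiplicity of $8/9$ can be arbitrarily large; see Proposition~\ref{prop:mult}.

\subsection{Relation to previous works}

In dimension $n\geq4$, exact values of $\lambda_1$ are attained by congruence manifolds. Burger--Li--Sarnak \cite{BLS} showed that $n-2$ belongs to the automorphic spectrum, and Bergeron--Clozel \cite{BC} deduced from Arthur's work that it is isolated and is the smallest positive point of that spectrum. For $n=3$ the number $n-2$ is the bottom of the spectrum of $\HH^3$, and the inequality $\lambda_1\geq1$ for congruence manifolds is Selberg's conjecture. Exact eigenvalues in $(0,1)$ should thus be sought on non-congruence manifolds. In the presence of cusps they are supplied by theta functions, the cubic one being due to Kubota \cite{Ku} (see also Patterson \cite{Pa}). The following table lists these exact eigenvalues.

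\begin{center}
\begin{tabular}{c|c|c|}
\cline{2-3}
 & with cusps & closed\\ \hline
\multicolumn{1}{|c|}{$n\geq4$} & $n-2$: \cite{BLS}, \cite{BC} & $n-2$: \cite{BLS}, \cite{BC}\\ \hline
\multicolumn{1}{|c|}{$n=3$} & $8/9$: \cite{Ku} & $8/9$: Theorem~\ref{thmB}\\ \hline
\end{tabular}
\end{center}

Our method is a comparison of trace formulas along the map $x\mapsto x^3$. Such a comparison was carried out for covers of the split group $\GL_2$ by Flicker \cite{Fl}, and developed for $\GL_r$ by Kazhdan--Patterson \cite{KP2} and Flicker--Kazhdan \cite{FK}. From these works we take the principle that only cubes contribute to the trace formula of the cover, and the use of the canonical lift of a cube. We carry out the comparison for the anisotropic group $G$, with explicit matching functions at all places, including $\fl$ and the primes ramified in $D$. The central terms then match as well, and this gives exact multiplicities. No result of \cite{Fl,KP2,FK} is needed in the proofs.

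Our results concern the archimedean spectrum, and we do not discuss Hecke operators. They do not improve the bounds towards Selberg's conjecture, and they leave open the corresponding problem for closed surfaces.

\part{The correspondence}

\section{Preliminaries}

Let $\A=\C\times\A_f$ be the ad\`ele ring of $F$, and let $\omega$ generate $\mu$. For a finite place $v$, let $\oo_v$ be the ring of integers of $F_v$, with maximal ideal $\pp_v$ and residue field of order $q_v$. Put $e_v=\mathrm{ord}_v(3)$, so that $e_\fl=2$ and $e_v=0$ otherwise. Absolute values are normalized to satisfy the product formula; thus $|z|_\infty=|z|^2$ and $|3|_\fl=1/9$.

Put $G_v=G(F_v)$, $G_\infty=\SL_2(\C)$, and
\[
K_v=G_v\cap\cO_v,\qquad K_v(m)=G_v\cap(1+\pp_v^m\cO_v).
\]
For $v\notin\Ram(D)$ we identify $\cO_v$ with $M_2(\oo_v)$. If $x\in G_v$ has reduced trace $t$, the Cayley--Hamilton theorem gives
\begin{equation}\label{eq:CH}
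x^3=(t^2-1)x-t.
\end{equation}
If $a^{\pm1}$ are the eigenvalues of $x$, then
\begin{equation}\label{eq:disc}
a^3-a^{-3}=(t^2-1)(a-a^{-1}).
\end{equation}

\subsection{The cubic cover}

We use the following standard properties of the threefold metaplectic cover of $\GL_4$ (see \cite[\S\S0.1--0.2]{KP1}).

\begin{thm}\label{thm:cover}
For each finite place $v$ there is a topological central extension $\widetilde{\GL}_4(F_v)$ of $\GL_4(F_v)$ by $\mu$ with the following properties.
\begin{enumerate}
\item It splits over an open subgroup. For $v\neq\fl$ it has a distinguished splitting $s_v$ over $\GL_4(\oo_v)$.
\item If $\diag(a_i)$ and $\diag(b_i)$ have determinant one, the commutator of their lifts is $\prod_i(a_i,b_i)_v^{-1}$, where $(\ ,\ )_v$ is the cubic Hilbert symbol.
\item Let $\widetilde{\GL}_4(\A_f)$ be the restricted product of these extensions with respect to the $s_v$, with the copies of $\mu$ identified. This extension of $\GL_4(\A_f)$ by $\mu$ has a splitting $\sigma$ over $\GL_4(F)$.
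\end{enumerate}
\end{thm}

In (3) the infinite place has been omitted, which is possible because it is complex and the cover is trivial there.

The ring of integers of $F$ is principal, so $\cO$ is free of rank four over it. Left multiplication therefore gives an embedding $G\subset\SL_4$ carrying each $K_v$ into $\SL_4(\oo_v)$. We denote by $\widetilde G_v$ and $\widetilde G(\A_f)$ the inverse images of $G_v$ and $G(\A_f)$. Since the extensions are central, $G_v$ and $G(\A_f)$ act on them by conjugation.

\subsection{Levels and the cubic character}

For each $v$, fix an integer $b_v>e_v$ so large that the following hold for every $k\geq b_v$:
\begin{itemize}
\item the cover splits over $K_v(k)$, and $K_v(k)$ is torsion-free;
\item $\log$ and $\exp$ are inverse bijections between $K_v(k)$ and the trace zero part of $\pp_v^k\cO_v$, and also between $1+\pp_v^k$ and $\pp_v^k$;
\item $[K_v(k):K_v(k+1)]=q_v^3$.
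\end{itemize}

\begin{defn}\label{def:level}
A \emph{level} is an ideal $\mathfrak n=\prod_{v\in S}\pp_v^{m_v}$, where $S\supset\Ram(D)\cup\{\fl\}$ is finite and $m_v':=m_v-e_v\geq b_v$ for all $v\in S$. We put
\[
(U_v,U_v')=\begin{cases}(K_v(m_v),K_v(m_v'))&\text{if }v\in S,\\ (K_v,K_v)&\text{if }v\notin S,\end{cases}
\]
and $U=\prod U_v$, $U'=\prod U'_v$, $\Gamma=G(F)\cap U$, $\Gamma'=G(F)\cap U'$.
\end{defn}

For $v\in S$, cubing is a bijection $U_v'\to U_v$, with inverse $u\mapsto\exp(\frac13\log u)$. We normalize the Haar measure of every $G_v$ by $\vol(U_v)=1$. Then
\begin{equation}\label{eq:vol}
\vol(U_v')=|3|_v^{-3},\qquad\vol(U')=729.
\end{equation}

For $v\in S$ choose a splitting $s_v$ over $U_v'$. The element $s_v(y^3)=s_v(y)^3$ is the cube of any lift of $y$, so the restriction of $s_v$ to $U_v$ does not depend on this choice. Together with the distinguished splittings outside $S$, we obtain a splitting $s_U:U\to\widetilde G(\A_f)$. The same observation shows that $s_U$ is compatible with replacing $\mathfrak n$ by a level divisible by it.

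\begin{defn}
The character $\chi:\Gamma\to\mu$ is defined by $\sigma(\gamma)=\chi(\gamma)s_U(\gamma)$. We let $R_\chi$ be the right regular representation of $G_\infty$ on the space $L^2(\Gamma\backslash G_\infty,\chi)$ of functions $h$ with $h(\gamma g)=\chi(\gamma)h(g)$.
\end{defn}

\subsection{Harmonic analysis on $\SL_2(\C)$}

For a regular semisimple element $x$ with centralizer $T$, over a local field or over $\A_f$, we write
\[
O_x(\varphi)=\int_{T\backslash G}\varphi(g^{-1}xg)\,dg.
\]
If $x^3$ is also regular, it has the same centralizer, and we use the same measure for $O_x$ and $O_{x^3}$. On the diagonal torus of $G_\infty$ we use $d^\times z=du\,d\theta$, where $z=e^{u+i\theta}$, and we transport this measure to its conjugates. For $\varphi\in C_c^\infty(G_\infty)$ put
\[
H_\varphi(z)=|z-z^{-1}|^2\,O_{\diag(z,z^{-1})}(\varphi).
\]

We recall the following facts. See \cite[Chapters II, X, XI, XVI]{Kn}, and \cite{Bo} for the surjectivity in (2).

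\begin{thm}\label{thm:arch}\
\begin{enumerate}
\item The irreducible unitary representations of $G_\infty$ are $\triv$, the $\pi_{k,s}$ with $s\in i\R$, and the $\pi_{0,s}$ with $0<s<1$. The only isomorphisms among them are $\pi_{k,s}\simeq\pi_{-k,-s}$.
\item The function $H_\varphi$ extends smoothly to $\C^\times$, and $\varphi\mapsto H_\varphi$ maps $C_c^\infty(G_\infty)$ onto the space of functions in $C_c^\infty(\C^\times)$ invariant under $z\mapsto z^{-1}$.
\item We have $\tr\pi_{k,s}(\varphi)=\int_{\C^\times}H_\varphi\,\xi_{k,s}\,d^\times z$ and $\tr\triv(\varphi)=\tr\pi_{0,1}(\varphi)-\tr\pi_{2,0}(\varphi)$.
\item There is a constant $c$ such that $\varphi(1)=c\,(\partial_u^2+\partial_\theta^2)H_\varphi(e^{u+i\theta})\vert_{u=\theta=0}$ for all $\varphi$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:arch}
For every $\varphi\in C_c^\infty(G_\infty)$ there is $\varphi'\in C_c^\infty(G_\infty)$ such that:
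\begin{enumerate}
\item $|t^2-1|_\infty\,O_{\delta^3}(\varphi)=O_\delta(\varphi')$ whenever $\delta^3$ is regular semisimple, where $t=\tr\delta$;
\item $\varphi'(1)=9\varphi(1)$;
\item for $\rho$ irreducible and unitary, $\tr\rho(\varphi')=\frac13\tr\rho^\flat(\varphi)$ if $\rho^\flat$ is defined, and $\tr\rho(\varphi')=0$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:arch}(2) we can choose $\varphi'$ with $H_{\varphi'}(z)=H_\varphi(z^3)$. Then (1) follows from \eqref{eq:disc}, and (2) from Theorem~\ref{thm:arch}(4).

Since $H_{\varphi'}(\omega z)=H_{\varphi'}(z)$, we have $\tr\pi_{k,s}(\varphi')=0$ for $3\nmid k$. Moreover $\xi_{3k,s}(z)=\xi_{k,s/3}(z^3)$, and the pushforward of $d^\times z$ under cubing is $\frac13d^\times z$. Hence $\tr\pi_{3k,s}(\varphi')=\frac13\tr\pi_{k,s/3}(\varphi)$ for all $s\in\C$. In particular,
\[
\tr\triv(\varphi')=\tr\pi_{0,1}(\varphi')-\tr\pi_{2,0}(\varphi')=\tfrac13\tr\pi_{0,1/3}(\varphi).\qedhere
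\]
\end{proof}

\section{Main theorems}

In this section we fix a level $\mathfrak n$ and compute the trace of $R_\chi(\varphi)$ in two steps. We first show that only the cubes in $G(F)$ contribute, and that they do so as if $\chi$ were trivial. We then rewrite the sum over cubes as the geometric side of the trace formula for $G$ itself.

\subsection{Cubes in the cover}

For $x$ in $G_v$ or $G(\A_f)$, let $x^*$ denote the cube of any lift of $x$. It is a lift of $x^3$, and it is independent of the choice.

\begin{lem}\label{lem:star}
Let $g,x,y,w\in G_v$.
\begin{enumerate}
\item $(gxg^{-1})^*=gx^*g^{-1}$.
\item If $x$ and $y$ commute, then $(xy)^*=x^*y^*$.
\item If $w^3=1$ and $w\neq1$, then $v\notin\Ram(D)$, the element $w$ is conjugate in $G_v$ to $\diag(\omega,\omega^{-1})$, and $w^*=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. In (2), lifts satisfy $\tilde y\tilde x=\zeta\tilde x\tilde y$ with $\zeta\in\mu$, so $(\tilde x\tilde y)^3=\zeta^3\tilde x^3\tilde y^3=\tilde x^3\tilde y^3$.

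In (3) we have $(w-1)(w-\omega)(w-\omega^2)=0$. The scalars $\omega$ and $\omega^2$ do not have reduced norm one, so $w$ is not scalar. Thus $D_v$ is split and $w$ has eigenvalues $\omega^{\pm1}$. An element of $\SL_2(F_v)$ that is diagonalizable over $F_v$ can be diagonalized by $\SL_2(F_v)$, with its eigenvalues in either order. In particular $w$ is conjugate to $w^{-1}$. Since $w^*\in\mu$ is central, (1) gives $w^*=(w^{-1})^*=(w^*)^{-1}$, and so $w^*=1$.
\end{proof}

\begin{prop}\label{prop:root}
Let $v$ be a finite place, and let $x\in G_v$ satisfy $x^3\in U_v$. Then $x=wy$ with commuting elements $w\in G_v$ and $y\in U_v'$ such that $w^3=1$. Moreover, $x^*=s_v(x^3)$.
\end{prop}

\begin{proof}
If $v\in S$, take $y=\exp(\frac13\log x^3)$. It lies in $U'_v$, commutes with $x$, and satisfies $y^3=x^3$.

Suppose $v\notin S$, and let $t=\tr x$. As $t^3-3t=\tr x^3$ is integral, so is $t$. If $t^2-1$ is a unit, then $x\in K_v$ by \eqref{eq:CH}, and we take $w=1$. Otherwise $t\equiv\pm1\pmod{\pp_v}$. Since $\omega\not\equiv\omega^{-1}\pmod{\pp_v}$, Hensel's lemma shows that
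\[
x=g\diag(a,a^{-1})g^{-1},\qquad a\equiv\pm\omega\pmod{\pp_v},
\]
for some $g\in G_v$. Put $w=g\diag(\omega,\omega^{-1})g^{-1}$ and $y=w^{-1}x$. Then $y^3=x^3\in K_v$, and $(\tr y)^2-1\equiv3$ is a unit. Hence $y\in K_v$ by \eqref{eq:CH}.

In all cases, Lemma~\ref{lem:star} gives $x^*=w^*y^*=s_v(y)^3=s_v(x^3)$.
\end{proof}

\subsection{The geometric side}

Since $D$ is a division algebra, a non-central element $\gamma\in G(F)$ generates a quadratic field extension $E=F(\gamma)$. Its centralizer $T_\gamma$ in $G$ is the norm one torus of $E/F$.

\begin{lem}\label{lem:inj}
The map $\delta\mapsto\delta^3$ sends non-central elements of $G(F)$ to non-central elements, and is injective on them. A non-central $\gamma$ is in its image if and only if $\gamma$ is a cube in $F(\gamma)^\times$.
\end{lem}

\begin{proof}
The polynomials $X^3\mp1$ split over $F$, so $\delta^3=\pm1$ forces $\delta\in F$. A cube root of a non-central $\gamma$ commutes with $\gamma$, and hence lies in $E=F(\gamma)$. If $\gamma=\varepsilon^3$ with $\varepsilon\in E$, then $N_{E/F}(\varepsilon)\in\mu$. The three cube roots $\zeta\varepsilon$, for $\zeta\in\mu$, have norms $\zeta^2N_{E/F}(\varepsilon)$, so exactly one of them has norm one.
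\end{proof}

For non-central $\gamma$, define a character $c_\gamma:T_\gamma(\A)\to\mu$ by
\[
h_f^{-1}\sigma(\gamma)h_f=c_\gamma(h)\,\sigma(\gamma),
\]
where $h_f$ is the finite part of $h$. It is continuous, and it is trivial on $T_\gamma(F)$ because $\sigma$ is a homomorphism.

\begin{lem}\label{lem:good}
If $c_\gamma$ is trivial, then $\gamma$ is a cube in $G(F)$.
\end{lem}

\begin{proof}
Let $v$ be a finite place that splits in $E=F(\gamma)$. The $E\otimes F_v$-module $D_v$ is free of rank two. Hence $T_\gamma(F_v)$ is conjugate in $\GL_4(F_v)$ to the group of matrices $\diag(b,b,b^{-1},b^{-1})$ with $b\in F_v^\times$. Let $\gamma$ correspond to $a$, so that $a^{\pm1}$ are the images of $\gamma$ in the two completions of $E$ above $v$.

By Theorem~\ref{thm:cover}(2), the triviality of $c_\gamma$ gives $(a,b)_v^{4}=(a,b)_v=1$ for all $b$. The Hilbert symbol is non-degenerate, so $a$ is a cube in $F_v$. Thus every prime of $E$ lying over a split prime of $F$ splits completely in the Kummer extension $E(\gamma^{1/3})$. These primes have Dirichlet density one, so the extension is trivial by Chebotarev's theorem. We conclude by Lemma~\ref{lem:inj}.
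\end{proof}

For an algebraic group $T$ over $F$, write $[T]=T(F)\backslash T(\A)$. The quotients $[G]$ and $[T_\gamma]$ are compact.

\begin{prop}\label{prop:geom}
For $\varphi\in C_c^\infty(G_\infty)$ we have
\[
\tr R_\chi(\varphi)=\vol[G]\,\varphi(1)+\sum_{\{\delta\}}\vol[T_\delta]\,O_{\delta^3}(\varphi)\,O_{\delta^3}(\one_U),
\]
where $\{\delta\}$ runs over the non-central conjugacy classes of $G(F)$.
\end{prop}

\begin{proof}
Define $\Psi:\widetilde G(\A_f)\to\C$ by $\Psi(\zeta s_U(u))=\zeta$ for $\zeta\in\mu$ and $u\in U$, and by $\Psi=0$ elsewhere. It is invariant under conjugation by $U$, and $\Psi(\zeta\tilde g)=\zeta\Psi(\tilde g)$. For $\gamma\in G(F)$, the value $\Psi(\sigma(\gamma))$ is $\chi(\gamma)$ if $\gamma\in\Gamma$, and is zero otherwise. The function
\[
J(g)=\sum_{\gamma\in G(F)}\varphi(g_\infty^{-1}\gamma g_\infty)\,\Psi(g_f^{-1}\sigma(\gamma)g_f)
\]
is left $G(F)$-invariant and right $U$-invariant. By strong approximation, $[G]=\Gamma\backslash(G_\infty\times U)$. Integrating the kernel of $R_\chi(\varphi)$ over the diagonal, we therefore obtain
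\[
\tr R_\chi(\varphi)=\int_{\Gamma\backslash G_\infty}\sum_{\gamma\in\Gamma}\chi(\gamma)\varphi(g^{-1}\gamma g)\,dg=\int_{[G]}J(g)\,dg.
\]

We group the terms of $J$ by conjugacy classes; by compactness only finitely many classes contribute. The element $1$ gives $\vol[G]\varphi(1)$, and $-1$ gives zero because $-1\notin U$. After unfolding, a non-central class $\{\gamma\}$ gives
\[
\Bigl(\int_{[T_\gamma]}c_\gamma(h)\,dh\Bigr)\int_{T_\gamma(\A)\backslash G(\A)}\varphi(g_\infty^{-1}\gamma g_\infty)\,\Psi(g_f^{-1}\sigma(\gamma)g_f)\,dg.
\]
By Lemma~\ref{lem:good} this vanishes unless $\gamma=\delta^3$ with $\delta\in G(F)$.

If $\gamma=\delta^3$, then $T_\gamma=T_\delta$ and $\sigma(\gamma)=\sigma(\delta)^3=\delta^*$. Thus $g_f^{-1}\sigma(\gamma)g_f=(g_f^{-1}\delta g_f)^*$ for all $g_f$. It follows that $c_\gamma=1$, and Proposition~\ref{prop:root}, applied at every finite place, gives
\[
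\Psi(g_f^{-1}\sigma(\gamma)g_f)=\one_U(g_f^{-1}\delta^3g_f).
\]
Finally, $\{\delta\}\mapsto\{\delta^3\}$ is injective by Lemma~\ref{lem:inj}.
\end{proof}

\subsection{Matching at the finite places}

For $v\in S\smallsetminus\Ram(D)$ put
\[
A_v=\omega(1+\pp_v^{m_v'}),\qquad\Omega_v=\{x\in K_v:\ x\text{ has an eigenvalue in }A_v\}.
\]
Since $m_v'>e_v$ and $1+\omega$ is a unit, $A_v$ is disjoint from $\pm(1+\pp_v^{m_v'})$. In particular $1\notin\Omega_v$, and the map $a\mapsto a+a^{-1}$ has non-zero derivative on $A_v$. The image of $A_v$ under this map is compact and open, and hence so is $\Omega_v$.

\begin{defn}\label{def:f}
Let $f=\prod_vf_v\in C_c^\infty(G(\A_f))$, where
\[
f_v=\begin{cases}
\one_{K_v}&\text{if }v\notin S,\\
|3|_v\one_{U_v'}&\text{if }v\in\Ram(D),\\
|3|_v\one_{U_v'}+q_v^{-m_v}\one_{\Omega_v}&\text{if }v\in S\smallsetminus\Ram(D).
\end{cases}
\]
\end{defn}

The function $f$ is non-negative. Since $\Ram(D)$ is non-empty and $-1\notin U_v'$ for $v\in S$, we have
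\begin{equation}\label{eq:center}
f(1)=1/9,\qquad f(-1)=0.
\end{equation}

\begin{prop}\label{prop:match}
Let $v$ be a finite place, and let $\delta\in G_v$ have trace $t$. If $\delta^3$ is regular semisimple, then
\[
|t^2-1|_v\,O_{\delta^3}(\one_{U_v})=O_\delta(f_v).
\]
\end{prop}

\begin{proof}
The assertion is independent of the choice of invariant measure. Suppose for a moment that $D_v$ is split and $x=\diag(a,a^{-1})$, with $a\in\oo_v^\times$ and $a\neq\pm1$. By the Iwasawa decomposition, we can normalize the measure so that
\[
O_x(\psi)=\int_{F_v}\psi\begin{pmatrix}a&(a-a^{-1})b\\0&a^{-1}\end{pmatrix}db,\qquad\vol(\oo_v)=1,
\]
for all $\psi$ invariant under conjugation by $K_v$. Thus
\begin{equation}\label{eq:split}
O_x(\one_{K_v})=|a-a^{-1}|_v^{-1},\qquad
O_x(\one_{K_v(m)})=q_v^{-m}|a-a^{-1}|_v^{-1}\ \text{ if }a\in1+\pp_v^m.
\end{equation}

\emph{The case $v\notin S$.} If $t\notin\oo_v$, both sides vanish. If $t\in\oo_v$ and $t^2-1$ is a unit, then by \eqref{eq:CH} a conjugate of $\delta$ lies in $K_v$ if and only if its cube does, and the identity follows. Otherwise $t\equiv\pm1\pmod{\pp_v}$. As in the proof of Proposition~\ref{prop:root}, $\delta$ is then conjugate to $\diag(a,a^{-1})$ with $a\in\oo_v^\times$, and the identity follows from \eqref{eq:split} and \eqref{eq:disc}.

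\emph{The case $v\in S$.} Let $x$ be a conjugate of $\delta$ with $x^3\in U_v$, and write $x=wy$ as in Proposition~\ref{prop:root}. If $w\neq1$, then by Lemma~\ref{lem:star}(3) the algebra $D_v$ is split and $y$ preserves the two eigenlines of $w$. The eigenvalues of $y\in U_v'$ then lie in $1+\pp_v^{m_v'}$. Hence $w\neq1$ implies that
\begin{equation}\label{eq:exc}
v\notin\Ram(D)\text{ and $\delta$ has an eigenvalue }a\in A_v.
\end{equation}

Suppose that \eqref{eq:exc} fails. Then a conjugate $x$ of $\delta$ satisfies $x^3\in U_v$ if and only if $x\in U_v'$, and the term involving $\Omega_v$ does not contribute to $O_\delta(f_v)$. Therefore
\[
O_{\delta^3}(\one_{U_v})=O_\delta(\one_{U_v'})=|3|_v^{-1}O_\delta(f_v).
\]
If these integrals are non-zero, then $t\equiv2\pmod{\pp_v^{m_v'}}$. As $m_v'>e_v$, this gives $|t^2-1|_v=|3|_v$, as required.

Suppose that \eqref{eq:exc} holds. Then $\delta$ is conjugate to $\diag(a,a^{-1})$, its class does not meet $U_v'$, and $a^3\in1+\pp_v^{m_v}$. Every conjugate of $\delta$ in $K_v$ lies in $\Omega_v$. By \eqref{eq:split},
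\[
O_{\delta^3}(\one_{U_v})=q_v^{-m_v}|a^3-a^{-3}|_v^{-1},\qquad O_\delta(f_v)=q_v^{-m_v}|a-a^{-1}|_v^{-1},
\]
and we conclude by \eqref{eq:disc}.
\end{proof}

\subsection{The multiplicity formula}

Write the regular representation $R$ of $G(\A)$ on $L^2([G])$ as $\widehat\bigoplus_\Pi m(\Pi)\,\Pi_\infty\otimes\Pi_f$.

\begin{thm}\label{thm:main}
Let $D$ and the level $\mathfrak n$ be arbitrary, and let $f$ be as in Definition~\ref{def:f}. Then $m(\tau;\Gamma,\chi)=0$ unless $\tau=\rho^\flat$ for an irreducible unitary representation $\rho$, and
\[
m(\rho^\flat;\Gamma,\chi)=\frac13\sum_{\Pi:\ \Pi_\infty\simeq\rho}m(\Pi)\,\tr\Pi_f(f).
\]
\end{thm}

\begin{proof}
Let $\varphi\in C_c^\infty(G_\infty)$, and let $\varphi'$ be as in Lemma~\ref{lem:arch}. By \eqref{eq:center}, the trace formula for the compact quotient $[G]$ reads
\[
\tr R(\varphi'\otimes f)=\tfrac19\vol[G]\,\varphi'(1)+\sum_{\{\delta\}}\vol[T_\delta]\,O_\delta(\varphi')\,O_\delta(f).
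\]
The first term equals $\vol[G]\varphi(1)$ by Lemma~\ref{lem:arch}(2).

Let $\delta\in G(F)$ be non-central, with trace $t$. Then $\delta^3$ is non-central, so $t^2-1\in F^\times$ by \eqref{eq:CH}. Multiplying the identities of Lemma~\ref{lem:arch}(1) and Proposition~\ref{prop:match} over all places, and applying the product formula to $t^2-1$, we get
\[
O_\delta(\varphi')\,O_\delta(f)=O_{\delta^3}(\varphi)\,O_{\delta^3}(\one_U).
\]
Hence $\tr R_\chi(\varphi)=\tr R(\varphi'\otimes f)$ by Proposition~\ref{prop:geom}. By Lemma~\ref{lem:arch}(3), this says that
\begin{equation}\label{eq:spectral}
\sum_\tau m(\tau;\Gamma,\chi)\tr\tau(\varphi)=\frac13\sum_{\Pi:\ \Pi_\infty^\flat\text{ defined}}m(\Pi)\,\tr\Pi_f(f)\,\tr\Pi_\infty^\flat(\varphi).
\end{equation}

Both sums converge absolutely, since $R_\chi(\varphi)$ and $R(\varphi'\otimes f)$ are of trace class. The function $f$ is bi-invariant under an open compact subgroup, so only finitely many $\Pi$ with a given $\Pi_\infty$ contribute. Now recall the linear independence of characters \cite[Lemma~6.1]{LL}: if a sum $\sum_\tau a_\tau\tr\tau(\varphi)$ over inequivalent irreducible unitary representations converges absolutely to zero for every $\varphi\in C_c^\infty(G_\infty)$, then every $a_\tau$ vanishes. Applying this to \eqref{eq:spectral}, and using the injectivity of $\rho\mapsto\rho^\flat$, we obtain the result.
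\end{proof}

\begin{cor}\label{cor:ram}
Assume \eqref{eq:ram}. Then only representations of the form $\rho^\flat$ occur in $R_\chi$, and
\[
m(\rho^\flat;\Gamma,\chi)=27\,m(\rho;\Gamma').
\]
\end{cor}

\begin{proof}
In this case $f=\frac19\one_{U'}$, so $\tr\Pi_f(f)=81\dim\Pi_f^{U'}$ by \eqref{eq:vol}. By strong approximation, $L^2([G])^{U'}=L^2(\Gamma'\backslash G_\infty)$.
\end{proof}

\part{Applications}

\section{Preliminaries}

\subsection{Eigenvalues and cohomology}\label{subsec:dict}

Let $\Lambda\subset G_\infty$ be a torsion-free cocompact lattice. The Laplace spectrum of $\Lambda\backslash\HH^3$ consists of the eigenvalue $0$, which comes from $\triv$, and of the numbers $1-s^2$ with multiplicity $m(\pi_{0,s};\Lambda)$. For $j\geq0$, Matsushima's formula \cite[Chapter~VII]{BW} gives
\begin{equation}\label{eq:mats}
\dim H^1\bigl(\Lambda,\Sym^j\C^2\otimes\overline{\Sym^j\C^2}\bigr)=m(\pi_{2j+2,0};\Lambda).
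\end{equation}

By Theorem~\ref{thm:arch}(1), every irreducible unitary representation of $G_\infty$ is isomorphic to its complex conjugate. Thus $R_\chi\simeq R_{\bar\chi}$. If $\chi$ is non-trivial, it follows that
\begin{equation}\label{eq:cover}
m(\tau;\ker\chi)=m(\tau;\Gamma)+2\,m(\tau;\Gamma,\chi).
\end{equation}

\subsection{Bounds towards Selberg's conjecture}

\begin{thm}\label{thm:BB}
Let $\Pi$ be a non-trivial irreducible constituent of $L^2([G])$. Then $\Pi_\infty$ is non-trivial, and if $\Pi_\infty\simeq\pi_{0,s}$ with $0<s<1$, then $s\leq7/32$.
\end{thm}

\begin{proof}
The first assertion is strong approximation. By \cite{LL}, $\Pi$ occurs in the restriction of an automorphic representation of $(D\otimes\A)^\times$, which is then infinite-dimensional. By \cite[Theorem~14.4]{JL}, the archimedean component of the latter is that of a cuspidal representation of $\GL_2(\A)$. Blomer--Brumley \cite[Theorem~1]{BB}, extending a theorem of Kim--Sarnak to all number fields, proved that the exponents of a unitary cuspidal representation of $\GL_2$ have real part at most $7/64$ in absolute value at every place. The exponents corresponding to $\pi_{0,s}$, with respect to $|\cdot|_\infty$, are $\pm s/2$.
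\end{proof}

Note that $1-(7/32)^2=975/1024>8/9$.

\section{General case}

In this section $D$ is any quaternion division algebra over $F$, and $\mathfrak n$ is any level.

\subsection{On the first eigenvalue}

\begin{thm}\label{thm:first}
The character $\chi$ has order $3$, and $\lambda_1(\widetilde M)=8/9$. This eigenvalue has multiplicity $\frac23\int_{G(\A_f)}f$, and every other positive eigenvalue of $\widetilde M$ is at least $975/1024$.
\end{thm}

\begin{proof}
The trivial representation is not of the form $\rho^\flat$, so by Theorem~\ref{thm:main} it does not occur in $R_\chi$. Hence $\chi\neq1$, and \eqref{eq:cover} applies.

The only constituent $\Pi$ of $L^2([G])$ with $\Pi_\infty=\triv$ is the space of constant functions. Since $f$ is non-negative and non-zero, Theorem~\ref{thm:main} gives
\[
m(\pi_{0,1/3};\Gamma,\chi)=\frac13\int_{G(\A_f)}f>0.
\]
Any other complementary series representation $\pi_{0,s}$ occurring in $R_\chi$ equals $\Pi_\infty^\flat$ for a non-trivial $\Pi$. It therefore has $s\leq7/96$ by Theorem~\ref{thm:BB}. By the same theorem, those occurring in $L^2(\Gamma\backslash G_\infty)$ have $s\leq7/32$. The result now follows from \eqref{eq:cover}, because $\pi_{0,1/3}$ corresponds to the eigenvalue $1-1/9$.
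\end{proof}

\subsection{Towers}

\begin{cor}\label{cor:tower}
Let $N$ be a closed arithmetic hyperbolic $3$-manifold with invariant trace field $\Q(\sqrt{-3})$. There is a tower of closed hyperbolic $3$-manifolds commensurable with $N$, with injectivity radius tending to infinity, all of which have $\lambda_1=8/9$. These towers lie in infinitely many commensurability classes as $N$ varies.
\end{cor}

\begin{proof}
The invariant quaternion algebra $D$ of $N$ is a division algebra over $F$, and $N$ is commensurable with the manifolds $M$ attached to $D$. Moreover, the commensurability class determines $D$ up to an automorphism of $F$; see \cite[Chapter~8]{MR}. There are infinitely many such algebras.

Fix a level $\mathfrak n$ and consider the levels $\fl^i\mathfrak n$ for $i\geq0$. The corresponding groups $\Gamma_i$ are nested normal subgroups of finite index in the cocompact lattice $\Gamma_0$, and their intersection is trivial. Hence the injectivity radius of $\Gamma_i\backslash\HH^3$ tends to infinity. By the compatibility of the splittings $s_U$, the character $\chi_i$ is the restriction of $\chi_0$. The manifolds $\ker(\chi_i)\backslash\HH^3$ therefore form a tower, and Theorem~\ref{thm:first} applies to each of them.
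\end{proof}

\section{Ramified case}

In this section we assume that $\fl\in\Ram(D)$.

\subsection{On the multiplicity of the first eigenvalue}

\begin{prop}\label{prop:mult}
The eigenvalue $8/9$ of $\widetilde M$ has multiplicity
\[
54\prod_{v\in S\smallsetminus\Ram(D)}\bigl(1+(q_v+1)q_v^{m_v-1}\bigr).
\]
\end{prop}

\begin{proof}
By \eqref{eq:vol}, $\int f_\fl=81$, and $\int f_v=1$ if $v\notin S$ or $v\in\Ram(D)\smallsetminus\{\fl\}$.

Let $v\in S\smallsetminus\Ram(D)$, and put $m=m_v=m_v'$. As $\omega-\omega^{-1}$ is a unit at $v$, Hensel's lemma shows that $\Omega_v$ is the inverse image of the set of elements of trace $-1$ in $\SL_2(\oo_v/\pp_v^m)$. Such an element is the same as an ordered decomposition of $(\oo_v/\pp_v^m)^2$ into two free modules of rank one, namely its eigenspaces for $\omega$ and $\omega^{-1}$. There are $(q_v+1)q_v^{m-1}\cdot q_v^m$ such decompositions. Hence $\int f_v=1+(q_v+1)q_v^{m-1}$, and we conclude by Theorem~\ref{thm:first}.
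\end{proof}

\subsection{On the full spectrum}

\begin{thm}\label{thm:spec}
Assume \eqref{eq:ram}. Then
\[
\spec(\widetilde M)=\spec(M)\ \sqcup\ 54\cdot\Bigl\{\frac{8+\lambda}{9}:\lambda\in\spec(M')\Bigr\},
\]
the eigenvalue $8/9$ has multiplicity $54$, and
\[
b_1(\widetilde M)=b_1(M)+54\dim H^1\bigl(\Gamma',\Sym^2\C^2\otimes\overline{\Sym^2\C^2}\bigr).
\]
\end{thm}

\begin{proof}
A representation $\rho^\flat$ is spherical if and only if $\rho$ is. If $\rho$ corresponds to the eigenvalue $\lambda=1-s^2$, where $s=1$ for $\rho=\triv$, then $\rho^\flat$ corresponds to $1-s^2/9=(8+\lambda)/9$. The first formula thus follows from Corollary~\ref{cor:ram} and \eqref{eq:cover}. The multiplicity of $8/9$ is given by Proposition~\ref{prop:mult}. Since $\pi_{6,0}^\flat=\pi_{2,0}$, the last formula follows from Corollary~\ref{cor:ram}, \eqref{eq:cover}, and \eqref{eq:mats} with $j=0$ and $j=2$.
\end{proof}

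\begin{rmk}
The constant $27$ in Corollary~\ref{cor:ram} agrees with Weyl's law. Dividing all spectral parameters by $3$ multiplies the leading term of the counting function by $27$, and $27\cdot27=729=\vol(M)/\vol(M')$.
\end{rmk}

\end{document}
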